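# 3d mirror symmetry of vertex functions in affine type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Aganagic–Okounkov mirror symmetry conjecture for the K-theoretic vertex functions of cyclic quiver varieties. These include the Hilbert schemes of points in $\mathbb C^2$ and the instanton moduli spaces of every rank on $\mathbb C^2$ and on $\mathbb C^2/\mathbb Z_l$. We also prove mirror symmetry of elliptic stable envelopes for instantons of every rank on $\mathbb C^2$. The proof writes a vertex function and its mirror as traces of two transfer matrices, and uses finite type A identities to show that these matrices are conjugate.

## 1. Introduction

### 1.1 The problem and previous results

Three-dimensional mirror symmetry exchanges the equivariant and Kähler parameters of two symplectic varieties $X$ and $X^!$. Aganagic and Okounkov [AO] predicted that the elliptic stable envelope transforms the quasimap vertex function of $X$ into that of $X^!$.

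This was proved for hypertoric varieties by Smirnov–Zhou [SZ], for cotangent bundles of complete flag varieties by Dinkins [D], and for all bow varieties of finite type A by Botta–Dinkins [BD]. Botta–Rimányi [BR] proved mirror symmetry of the stable envelopes themselves in finite type A. Affine type A is posed as an open problem in the introduction of [BD].

For instanton spaces, Koroteev–Zeitlin [KZ] studied quantum K-theory rings, which describe the $q\to1$ asymptotics of vertex functions. They obtained self-duality for $\mathrm{Hilb}^n(\mathbb C^2)$ and proposed the mirror in higher rank. The recent preprint [C] appears to concern a related symmetry for the Hilbert scheme. Its text was not available to me, and I claim no priority for that special case.

Here we prove the conjecture for all cyclic quivers and all dimension and framing vectors.

### 1.2 Notation

Let $K=\mathbb Q(q,t)$, $\tau=q/t$ and $(x)_d=(x;q)_d$. A *character* is a Laurent polynomial with integer coefficients. The operation $*$ inverts all variables, and $E^\sharp=t^{-1}E^*$. For a monomial $w$, put
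$$G_t(w)=\frac{(qw)_\infty}{(tw)_\infty}.$$
For a monomial $w$ not involving $q$, put
$$\{wq^d\}=\frac{(tw)_d}{(qw)_d},\qquad \deg(wq^d)=d.$$
Extend $G_t$ and $\{\cdot\}$ multiplicatively to characters, and $\deg$ additively. Reversing Pochhammer symbols gives the *flip rule*
$$\{E^\sharp\}=\tau^{\deg E}\{E\}.\tag{1}$$

### 1.3 Cyclic quiver varieties and their mirrors

Fix $r,l\ge1$. A *periodic matrix* is an array $M=(M_{j,i})_{j,i\in\mathbb Z}$ of zeros and ones with $M_{j+r,i-l}=M_{j,i}$, such that each row $j$ is $0$ for $i\ll0$ and $1$ for $i\gg0$. Its transpose is again periodic, with $r$ and $l$ exchanged.

Let $n_{j,i}=\sum_{i'\le i}M_{j,i'}$, and define the charge $c_j$ by $n_{j,i}=i-c_j$ for $i\gg0$. Row $j$ is the boundary of a Young diagram whose $i$-th diagonal has
$$k_{j,i}=n_{j,i}-\max(i-c_j,0)$$
boxes. Let $X$ be the Nakajima variety of the cyclic quiver $\mathbb Z/l$ with dimension $\sum_{j\in\mathbb Z}k_{j,i}$ and framing $\#\{j\in\mathbb Z:c_j=i\}$ at vertex $i$. We use the standard stability condition, that the framing generates the representation. The diagrams of rows $1,\dots,r$ define a torus fixed point of $X$.

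Let $h_{j,i}=\sum_{j'\le j}n_{j',i}$. Two matrices have the same charges and dimensions exactly when their functions $h$ agree outside finitely many orbits of the period. We then say that they lie in the same *class*. A class is thus the fixed point set of $X$, and every nonempty framed cyclic quiver variety arises in this way.

The condition on $h$ is invariant under transposition. The transposed class defines the mirror $X^!$, together with a bijection of fixed points. This is the usual exchange of D5 and NS5 branes [NT].

For example, take $c_1=\dots=c_r=0$ and all dimensions equal to $n$. Then $X$ has $l$ vertices and framing $r$ at one of them. Its mirror has $r$ vertices of dimension $n$ and framing $l$ at one of them. For $l=1$, $X$ is the moduli space $\mathcal M_{r,n}$ of framed torsion-free sheaves on $\mathbb P^2$, and $X^!$ is the mirror proposed in [KZ].

Introduce variables $a_j,b_i$, and put
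$$u_j=a_j/a_{j+1},\qquad v_i=b_i/b_{i+1},\qquad u_{j+r}=u_j,\quad v_{i+l}=v_i,\qquad \kappa=u_1\cdots u_r.$$
The $u_j$ are coordinates on the torus that acts on the framing and scales the cycle. By varying the order and the charges of the rows, and reversing the cycle if necessary, one can place the limit $u\to0$ in any chamber.

A *configuration* is a periodic array of partitions $\lambda^{j,i}$, with finitely many nonempty in each row, such that

- $\lambda^{j,i}/\lambda^{j,i-1}$ is a horizontal strip if $M_{j,i}=1$;
- $\lambda^{j,i-1}/\lambda^{j,i}$ is a horizontal strip if $M_{j,i}=0$.

Configurations are reverse plane partitions on the $r$ diagrams, read by diagonals. They index the torus fixed quasimaps based at $M$. Put $d_{j,i}=|\lambda^{j,i}|$, $d_i=\sum_jd_{j,i}$, and
$$V_{j,i}=a_j\sum_{k=1}^{k_{j,i}}q^{\lambda^{j,i}_k}t^{n_{j,i}-k},\qquad V_i=\sum_jV_{j,i},\qquad W_i=\sum_{c_j=i}a_j,$$
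$$P=\sum_{i=1}^lV_i(W_i+V_{i+1}-V_i)^*.$$
At the empty configuration, $V_i$ is the character of the tautological bundle and $P$ is that of a polarization $T^{1/2}$. Thus $TX=T^{1/2}+(T^{1/2})^\sharp$ and $t=\hbar$. By localization [O, AO2], the vertex function at $M$ is
$$\mathrm{Ver}_M=\sum_\lambda\{P\}\prod_{i=1}^lz_i^{d_i}.\tag{2}$$
The usual signs and half-integer powers of $q,t$ are absorbed in the Kähler parameters $z_i$. We set
$$z_i=\tau^{\delta_i}v_i,\qquad\delta_i=\operatorname{rk}V_i-\operatorname{rk}V_{i-1}.$$

Finally, let
$$\alpha_{j,i}=a_jt^{\sum_{i'<i}M_{j,i'}},\qquad\beta_{j,i}=b_i\tau^{\sum_{j'<j}M_{j',i}},$$
$$N_M=\sum_{i=1}^l\sum_{j<j'}M_{j,i}(1-M_{j',i})\frac{\alpha_{j,i}}{\alpha_{j',i}},\qquad Z_M=G_t(N_M)\,\mathrm{Ver}_M.$$
Let $T_M^+$ be the sum of the weights of $T_MX$ that tend to $0$ with $u$. By Lemma 1 below, $N_M-T_M^+$ is the same at all fixed points. So $G_t(N_M)$ is the standard normalizing factor, up to a common scalar.

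A superscript $!$ denotes the same object built from the transposed matrix, with $(a,b,t)$ replaced by $(b,a,\tau)$.

### 1.4 Results

**Theorem A.** *For every periodic matrix $M$, we have $Z_M=Z_M^!$ in $K[[u_1,\dots,u_r,v_1,\dots,v_l]]$.*

The two sides are expansions of different meromorphic functions. To relate these, fix generic complex $q,t$ with $0<|q|<1$. Let $\Theta(w)=w^{1/2}(qw)_\infty(1/w)_\infty$, extended multiplicatively.

Let $\mathrm{Stab}(M)$ be the elliptic stable envelope for the chamber in which $T^+$ is repelling, normalized by $\mathrm{Stab}(M)|_M=\Theta(T_M^+)$. Choose its Kähler parameters so that $\mathrm{Stab}(M)/\Theta(T^{1/2})$ is multiplied by $z_i$ when a Chern root of $V_i$ is multiplied by $q$. This is the envelope $\mathrm{Stab}^\#$ of [AO, §6]. Put
$$S_{MM'}=\frac{\epsilon_{M'}}{\epsilon_M}\,\frac{\mathrm{Stab}(M)|_{M'}}{\Theta(T^+_{M'})},\qquad\epsilon_M=\left(\frac{\det T_M^+}{\det T_M^{1/2}}\right)^{1/2}.$$

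**Theorem B (mirror symmetry of vertex functions).** *For every cyclic quiver variety $X$ and every fixed point $M$,*
$$Z_M^!=\sum_{M'}S_{MM'}Z_{M'}$$
*as meromorphic functions of small nonzero $u_j,v_i$. The sum is over the fixed points of $X$.*

**Theorem C (mirror symmetry of stable envelopes).** *Suppose that on $X$, or on $X^!$, distinct fixed points have distinct tangent characters. Then $S^!=S^{-1}$. The hypothesis holds for $X=\mathcal M_{r,n}$, for all $r$ and $n$.*

By orthogonality of stable envelopes [AO], $S^{-1}$ is the normalized transposed matrix for the opposite chamber. So Theorem C is mirror symmetry in the sense of [RSVZ, KS]. I do not prove it without the stated hypothesis.

Koroteev and Zeitlin approach a cyclic quiver through long linear quivers with tails. We follow this idea, but use a family of tails large enough to span the state space of a transfer matrix. This determines the trace of that matrix. The argument is in Section 4. Sections 2 and 3 supply the lattice model and the finite type identity that it needs.

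## 2. A lattice model

We also allow finite matrices, with columns $1,\dots,L$ and no periodicity condition on $u,v$. In that case $\lambda^{j,0}=\lambda^{j,L}=\varnothing$ and $c_j=+\infty$, so that $k_{j,i}=n_{j,i}$ and $W_i=0$. The index $i$ runs over $1,\dots,L-1$ in $P$ and in (2), and over all columns in $N_M$.

Regard $(j,i)$ as a crossing of two lines, with $\lambda^{j,i}$ on the horizontal edge to its right. Put $\xi_{j,i}=\alpha_{j,i+1}\sum_k(q^{\lambda_k^{j,i}}-1)t^{-k}$ and
$$A_{j,i}=M_{j,i}\alpha_{j,i}+\xi_{j,i}-\xi_{j,i-1},\qquad B_{j,i}=(1-M_{j,i})\alpha_{j,i}-\xi_{j,i}+t\xi_{j,i-1}.$$
If $\mu\subset\lambda$ are the two partitions adjacent to the crossing, let
$$w_{j,i}=\begin{cases}\tau^{|\lambda|-|\mu|}\psi_{\lambda/\mu}&\text{if }M_{j,i}=1,\\ \varphi_{\lambda/\mu}&\text{if }M_{j,i}=0.\end{cases}$$
Here $\psi,\varphi$ are Macdonald's Pieri coefficients. The quantities $A_{j,i}/\alpha_{j,i}$, $B_{j,i}/\alpha_{j,i}$ and $w_{j,i}$ depend only on $M_{j,i}$ and the two adjacent partitions.

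**Lemma 1.** *We have*
$$Z_M=\sum_\lambda G_t\Big(\sum_i\sum_{j<j'}A_{j,i}B_{j',i}^*\Big)\prod_{j,i}w_{j,i}\Big(\frac{\beta_{j,i}}{\beta_{j,i+1}}\Big)^{d_{j,i}}.\tag{3}$$
*In the periodic case the inner sums and the product are taken modulo the period, and $N_M-T_M^+$ depends only on the charges.*

*Proof.* Write $P=\sum P_{jj'}$, where $P_{jj'}=\sum_iV_{j,i}(W_{j',i}+V_{j',i+1}-V_{j',i})^*$ and $W_{j,i}=a_j[i=c_j]$. Brackets denote indicator functions. The definitions give
$$A_{j,i}=\bar A_{j,i}+V_{j,i}-V_{j,i-1},\qquad B_{j,i}=\bar B_{j,i}-V_{j,i}+tV_{j,i-1},$$
with $\bar A_{j,i}=a_jt^{i-c_j-1}[i>c_j]$ and $\bar B_{j,i}=a_j[i\le c_j]$. Summation by parts yields
$$\sum_iA_{j,i}B_{j',i}^*=P_{jj'}+P_{j'j}^\sharp+C_{jj'}.\tag{4}$$
Here $C_{jj'}=\sum_i\bar A_{j,i}\bar B_{j',i}^*$ in the periodic case, and $C_{jj'}=V_{j,L}(a_{j'}-V_{j',L})^*$ in the finite case. Neither depends on $\lambda$. Summing (4) over $j<j'$ at the empty configuration proves the last assertion.

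Next fix a row $j$. Call characters $E,E'$ *equivalent* if $E+E^\sharp$ and $E'+E'^\sharp$ differ by terms free of $q$. If no Pochhammer factor is singular, (1) then gives $\{E\}=\tau^{(\deg E'-\deg E)/2}\{E'\}$. The singular monomials are $q^{-d}$ and $q^d/t$ with $d>0$. Interlacing excludes them from all characters in this proof.

With $x_k=q^{\lambda_k}t^{-k}$ and $y_k=q^{\mu_k}t^{-k}$, the formulas of [M, VI.6, Ex. 2] read
$$\psi_{\lambda/\mu}=\Big\{\sum_{k\le m\le n}\Big(\frac{x_k}{y_m}+\frac{y_k}{tx_{m+1}}-\frac{y_k}{y_m}-\frac{x_k}{tx_{m+1}}\Big)\Big\},\quad n\ge\ell(\mu),\tag{5}$$
$$\varphi_{\lambda/\mu}=\Big\{\sum_{k\le m\le n}\Big(\frac{x_k}{y_m}+\frac{y_k}{tx_{m+1}}-\frac{x_k}{x_m}-\frac{y_k}{ty_{m+1}}\Big)\Big\},\quad n\ge\ell(\lambda).$$
The two characters have degrees $0$ and $|\lambda|-|\mu|$.

Define $\tilde V_i$ like $V_{j,i}$, but with $k$ running up to $n_{j,i}$. Let $U_i$ be the sum of the ratios of its $k$-th and $m$-th terms over $k\le m$. In both cases, the character at crossing $i$ is equivalent to
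$$\tilde V_{i-1}\tilde V_i^*-U_{i-1}-(\tilde V_i\tilde V_i^*-U_i).$$
The sum along the row is therefore equivalent to $\sum_i\tilde V_i(\tilde V_{i+1}-\tilde V_i)^*$, in which only finitely many terms involve $q$. This is equivalent to $P_{jj}$, because $F_i=\tilde V_i-V_{j,i}$ is free of $q$ and satisfies $F_{i+1}-(1+t)F_i+tF_{i-1}=W_{j,i}$.

It remains to count powers of $\tau$. Put $\delta_{j,i}=k_{j,i}-k_{j,i-1}$ and $\eta_{j,i}=M_{j,i+1}-M_{j,i}$. Then
$$\deg P_{j'j}=\sum_i\big(d_{j',i}(\eta_{j,i}+\delta_{j,i})+d_{j,i}\delta_{j',i}\big).$$
The number of boxes added along row $j$ equals the number removed, and both equal $-\sum_id_{j,i}\eta_{j,i}$. Hence $\{P_{jj}\}=\tau^{-\sum_id_{j,i}\delta_{j,i}}\prod_iw_{j,i}$. Combining this with (1) and (4) gives
$$\{P\}\,\tau^{\sum_id_i\delta_i}=\Big\{\sum_i\sum_{j<j'}A_{j,i}B_{j',i}^*\Big\}\,\tau^{-\sum_i\sum_{j<j'}d_{j',i}\eta_{j,i}}\prod_{j,i}w_{j,i}.$$
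Since $\beta_{j',i}/\beta_{j',i+1}=v_i\tau^{-\sum_{j<j'}\eta_{j,i}}$, this is (3). ∎

At $u=0$ the rows in (3) decouple. Each becomes a sum of products of skew Macdonald functions, namely $P_{\lambda/\mu}(\tau\beta_{j,i})$ at the ones and $Q_{\lambda/\mu}(1/\beta_{j,i})$ at the zeros. As in [DS], the skew Cauchy identity [M, VI.7] gives one factor $G_\tau(\beta_{j,i}/\beta_{j,i'})$ for each one that precedes a zero. Thus
$$Z_M|_{u=0}=G_\tau(N_M^!)=Z_M^!|_{u=0},\qquad Z_M|_{v=0}=G_t(N_M)=Z_M^!|_{v=0}.\tag{6}$$

## 3. Finite matrices

**Proposition 2.** *For every finite matrix, $Z_M=Z_M^!$ in $K[[u,v]]$.*

This is a formal counterpart of the theorem of [BD]. We prove it because we need this exact form. The reduction to complete flags follows the strategy of [BR, BD].

For series with constant term $1$, write $F\sim F'$ if $F/F'=g(u)h(v)$. By (6), it suffices to show $\mathrm{Ver}_M\sim\mathrm{Ver}_M^!$.

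### 3.1 The Macdonald series

Let
$$D_m=t^{m(m-1)/2}\sum_{|I|=m}\ \prod_{k\in I,\,k'\notin I}\frac{tx_k-x_{k'}}{x_k-x_{k'}}\prod_{k\in I}T_{q,x_k}$$
be the commuting Macdonald operators. Put $s_k=q^{\gamma_k}t^{k-1}$. There is a unique series $f(x|s;t)=\sum_{\nu\ge0}f_\nu(s)x^\nu$ in the ratios $x_k/x_{k+1}$, with $f_0=1$, such that $x^\gamma f$ is an eigenfunction of $D_1$ [NS]. Here exponents are compared in the dominance order. By uniqueness, $D_m$ acts on $x^\gamma f$ by the elementary symmetric function $e_m(s)$.

**Lemma 3.**

(a) *On the torus of $s$, the poles of $f_\nu$ are simple. They lie on divisors $q^ms_k=s_{k'}$ with $k<k'$, $m\ge1$ and $m(\varepsilon_k-\varepsilon_{k'})\le\nu$.*

(b) *If $M$ is a permutation matrix with ones at $(\pi(i),i)$, then $\mathrm{Ver}_M=f(b|a_{\pi(1)},\dots,a_{\pi(L)};t)$.*

*Proof.* (a) For each $m$, the eigenvalue equation expresses $(e_m(s)-e_m(sq^\nu))f_\nu$ through the $f_\mu$ with $\mu<\nu$, with polynomial coefficients. So the pole order along a prime divisor can increase at $\nu$ only if $sq^\nu$ is a permutation of $s$ on that divisor.

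In codimension one the permutation must be a transposition. This forces $\nu=m(\varepsilon_k-\varepsilon_{k'})$ and $q^ms_k=s_{k'}$. The divisor determines $\nu$, and $e_1(s)-e_1(sq^\nu)$ vanishes simply on it.

(b) This is the explicit formula of [NS]; we check the normalization. Formula (2) does not depend on the order of the rows, so assume $\pi=\mathrm{id}$. Set $a_k=q^{-\Lambda_k}t^k$, for a partition $\Lambda$ with large gaps. Index the tableau formula for the Macdonald polynomial $P_\Lambda$ by the partitions $(\Lambda_k-d_{k,i})_{k\le i}$.

Here $\deg P=2\sum d_i$. By (5) and (1), the tableau weight is therefore $\tau^{\sum d_i}\{P\}$. Thus $P_\Lambda(1/b)=b^{-\Lambda}\mathrm{Ver}_M$ to any prescribed order in $v$, once the gaps are large enough. The left side is an eigenfunction of $D_1$ in $b$, with $s_k=a_k/t$. Such points $a$ are Zariski dense. ∎

**Lemma 4.** *If each row $j$ has exactly one $1$, in column $c(j)$, then $\mathrm{Ver}_M\sim f(a|s;\tau)$ with $s_j=\beta_{j,c(j)}$.*

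*Proof.* We use the standard kernel function argument; compare [KZ2]. All Macdonald operators in this proof have parameter $\tau$. Put
$$\Pi(y,x)=\prod_{j,j'}\frac{(\tau y_j/x_{j'})_\infty}{(y_j/x_{j'})_\infty},\qquad\Delta(x)=\prod_{j\ne j'}\frac{(x_j/x_{j'})_\infty}{(\tau x_j/x_{j'})_\infty},\qquad\zeta_i=v_i\tau^{-\delta_{i+1}}.$$
Define functions $F_i$ of variables indexed by $\{j:c(j)\le i\}$ by $F_1=1$ and
$$F_{i+1}(y)=\sum_{d}\operatorname*{Res}_{x_j=q^{d_j}y_j}\Pi(y,x)\Delta(x)F_i(x)\prod_jx_j^{\log_q\zeta_i}\frac{dx_j}{x_j}.$$
The sum is over all integer vectors, for generic $y$. Only $d\ge0$ contributes, so it is a formal series in $\zeta$ times a prefactor.

The Cauchy identity gives
$$D_1^{y}\,\Pi=\Big(\tau^{\delta_{i+1}}D_1^{1/x}+\frac{1-\tau^{\delta_{i+1}}}{1-\tau}\Big)\Pi.$$
The sum of residues is invariant under $q$-shifts of $x$, and the adjoint of $D_1^{1/x}$ with respect to $\Delta$ is $D_1^x$. By induction, $F_L(a)$ is an eigenfunction of $D_1$.

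Let $\Omega$ be the term of $F_L(a)$ with all degrees zero. The general term is $\Omega\{P^\sharp\}\zeta^d$, and $\deg P=\sum d_i(\delta_i+\delta_{i+1})$. Hence $F_L=\Omega\,\mathrm{Ver}_M$. Up to a constant,
$$\Omega=\prod_ja_j^{\log_q(\zeta_{c(j)}\cdots\zeta_{L-1})}\prod_{c(j)>c(j')}\frac{(\tau a_j/a_{j'})_\infty}{(a_j/a_{j'})_\infty}.$$
When $j>j'$, replace the factor $(\tau w)_\infty/(w)_\infty$, where $w=a_j/a_{j'}$, by $w^{-\log_q\tau}G_t(1/w)$. The two satisfy the same $q$-difference equation. We obtain an eigenfunction $a^\gamma g(u)\mathrm{Ver}_M$ with $g(0)=1$. Counting powers of $\tau$ gives
$$q^{\gamma_j}\tau^{j-1}=\frac{b_{c(j)}}{b_L}\,\tau^{\#\{j'<j:\ c(j')=c(j)\}}=\frac{s_j}{b_L}.$$
The $s_j$ are distinct monomials in $b,\tau$, so $e_1(sq^\nu)\ne e_1(s)$ for $\nu\ne0$. The eigenfunction is therefore unique up to a factor depending only on $v$. ∎

### 3.2 Splitting rows and columns

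Let $M$ be any nonzero finite matrix; the zero matrix is trivial. Form $M^\flat$ by giving each one of $M$ a row of its own, keeping its column. Order the positions $e=(j,i)$ of the ones lexicographically, and call the new row parameters $\tilde a_e$.

**Lemma 5.** *Each term of $\mathrm{Ver}_{M^\flat}$ is regular at $\tilde a_e=\alpha_e$, and the specialized series is $\mathrm{Ver}_M$.*

*Proof.* For $e$ in column $c$, a configuration of $M^\flat$ gives integers $d_{e,c}\ge\dots\ge d_{e,L}=0$. The only factors of $\{P\}$ that vanish under the specialization are $1-t\tilde a_e/\tilde a_{e'}$, where $e'$ is the next one after $e$ in the same row of $M$. If $e'$ is in column $c'$, this factor has multiplicity
$$\#\{c'-1\le i<L:d_{e,i}>d_{e',i+1}\}-\#\{c'\le i<L:d_{e,i}>d_{e',i}\}.$$
If $i$ is in the second set, then both $i$ and $i-1$ are in the first. So the multiplicity is nonnegative, and is zero exactly when the first set is empty.

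The surviving terms thus satisfy $d_{e,i+1}\le d_{e,i}\le d_{e',i+1}$. These are the interlacing conditions for $M$, with $\lambda^{j,i}$ listing the $d_{e,i}$ of row $j$ from right to left. On these terms, $V_i$ and $P$ specialize to those of $M$. ∎

*Proof of Proposition 2.* Split the columns in the same way, with parameters $\tilde b_e$. This gives a permutation matrix. Let $\tilde u$ and $\tilde v$ be the consecutive ratios of $\tilde a$ and $\tilde b$, each in its own order. Put
$$f_1=f(\tilde b|\tilde a;t),\qquad f_2=f(\tilde a|\tilde b;\tau),$$
pairing $\tilde a_e$ with $\tilde b_e$. By Lemmas 3(b) and 4, $f_1\sim f_2$. Hence
$$F:=f_1/(f_1|_{\tilde u=0})=f_2/(f_2|_{\tilde v=0}).$$

Call a consecutive ratio *internal* if its two variables come from the same row of $M$ (for $\tilde a$) or the same column (for $\tilde b$). Call it *external* otherwise. The specializations $\sigma_a:\tilde a_e\mapsto\alpha_e$ and $\sigma_b:\tilde b_e\mapsto\beta_e$ send internal ratios to constants, and external ratios to nonconstant monomials in $u$ or $v$.

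Let $R_a$ be the ring of rational functions of the internal $\tilde u$ that are regular at $0$ and at $\sigma_a$. Define $R_b$ similarly. We claim that
$$F\in(R_a\otimes_KR_b)[[\text{external ratios}]],\quad\text{with constant term }1.\tag{7}$$

Fix an external monomial of total degree $m$, and let
$$Q_a=\prod_{e<e'\text{ in one row}}\ \prod_{k=1}^m(1-q^k\tilde a_e/\tilde a_{e'}).$$
Two ones in the same row lie in different columns. Hence, by Lemma 3(a), $Q_a$ clears all purely internal denominators from every $\tilde v$-coefficient of $f_1$ of external degree at most $m$. After expanding in the external $\tilde u$, the coefficients are thus polynomials in the internal $\tilde u$.

Their degrees are bounded uniformly. Indeed, by Lemma 3(b), each term of $f_1$ is a constant multiple of a monomial in $\tilde v$ and of factors $(1-cw)/(1-c'w)$. Here $c,c'\in K^\times$, and $w$ is a squarefree monomial in $\tilde u$. A coefficient of external degree at most $m$ therefore has degree at most $m$ at infinity in each internal $\tilde u$.

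Dividing by $f_1|_{\tilde u=0}$ preserves these bounds. So the chosen coefficient of $F$, multiplied by $Q_a$, has bounded degree in the internal $\tilde u$. The same argument with $f_2$ gives a polynomial $Q_b$ that does this for the internal $\tilde v$. The coefficient times $Q_aQ_b$ is then a polynomial in all internal ratios. Neither $Q_a$ nor $Q_b$ vanishes at the specializations. For $m=0$ the bounds force the coefficient to be constant, hence $1$. This proves (7).

Now Lemma 4 gives $\mathrm{Ver}_{M^\flat}=g(\tilde u)h(v)\sigma_bF$. Setting $v=0$ shows that $g=1/(\sigma_bF|_{v=0})$. By (7) we may apply $\sigma_a$ to this identity, and Lemma 5 gives $\mathrm{Ver}_M\sim\sigma_a\sigma_bF$. Symmetrically, $\mathrm{Ver}_M^!\sim\sigma_b\sigma_aF$. The two specializations commute on the ring in (7). ∎

## 4. Proof of Theorem A

### 4.1 Two operators for each row

Let $R=K[[v]]$ and $\Lambda=K[p_1,p_2,\dots]$, with $\deg p_n=n$. For a finite interval $I$ of columns, put
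$$H_I=R\otimes\Lambda^{\otimes I},\qquad H_I^!=\text{the free }R\text{-module on }I\text{-tuples of partitions}.$$
These are graded modules with the same finite rank in each degree. Write $D$ for the degree operator and $|0\rangle,\langle0|$ for the vacuum vector and covector. Operators are specified by their blocks between graded pieces.

We use free bosons, as in the brane models of [FOS, Z]. Let $E^{[n]}$ be $E$ with all variables raised to the $n$-th power, and let $g_n=(t^n-q^n)/(n(1-q^n))$. Then $G_t(E)=\exp\sum g_nE^{[n]}$. The operators
$$\Gamma(A,B)=\exp\Big(\sum_ng_nA^{[n]}p_n\Big)\exp\Big(\sum_n(B^*)^{[n]}\frac\partial{\partial p_n}\Big)$$
satisfy
$$\langle0|\Gamma(A_h,B_h)\cdots\Gamma(A_1,B_1)|0\rangle=G_t\Big(\sum_{j<j'}A_jB_{j'}^*\Big).\tag{8}$$
For a row $j$ of a finite matrix with columns $I$, define an operator on $H_I$ by
$$\mathsf R_j=\sum_{\text{configurations of row }j}\ \prod_iw_{j,i}\Big(\frac{\beta_{j,i}}{\beta_{j,i+1}}\Big)^{d_{j,i}}\ \bigotimes_{i\in I}\Gamma(A_{j,i},B_{j,i}).$$

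In the mirror model the partitions lie on vertical edges. Define $\mathsf R_j^!$ on $H_I^!$ by its entries between the tuple $\mu$ above row $j$ and the tuple $\nu$ below it:
$$\langle\nu|\mathsf R_j^!|\mu\rangle=G_\tau\Big(\sum_{i<i'}A^!_{j,i}(B^!_{j,i'})^*\Big)\prod_iw^!_{j,i}\,\alpha_{j,i}^{|\nu^i|-|\mu^i|}.$$
Here $A^!,B^!,w^!$ are the mirror data at the crossing $(j,i)$. The entry is zero if interlacing fails.

For both operators, the block from degree $d$ to degree $d'$ is $a_j^{d'-d}$ times a matrix over $R$. That matrix depends only on the entries of the row and the ratios of the $\beta_{j,i}$. For a finite matrix with $h$ rows, (3), (8) and Proposition 2 give
$$\langle0|\mathsf R_h\cdots\mathsf R_1|0\rangle=Z_M=Z_M^!=\langle0|\mathsf R_h^!\cdots\mathsf R_1^!|0\rangle.\tag{9}$$

We will use the following fact repeatedly:

$(*)$ At a crossing with empty adjacent partitions, $w=1$. If its entry is $0$ then $A=0$, and if its entry is $1$ then $B=0$. The same holds in the mirror model.

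### 4.2 Periodic partition functions are traces

Let $M$ be periodic. Choose an interval $I_0$ of at least $l$ columns such that rows $j\le0$ are zero to its left and rows $j\ge1$ are one to its right. Put $I_1=I_0-l$ and $I=I_0\cup I_1$. By periodicity, rows $1,\dots,r$ are zero to the left of $I$ and one to its right.

Define $\mathsf T$ as the composite
$$H_{I_0}\hookrightarrow H_I\xrightarrow{\ \mathsf R_r\cdots\mathsf R_1\ }H_I\twoheadrightarrow H_{I_1}\cong H_{I_0}.$$
The first map inserts vacua, the third projects onto vacua, and the last translates by $l$. Define $\mathsf T^!$ in the same way. Let $\mathsf T_d$ and $\mathsf T_d^!$ be the blocks from degree $d$ to degree $d$. Then $\kappa^d\mathsf T_d$ and $\kappa^d\mathsf T_d^!$ have entries in $u_r^dR[[u_1,\dots,u_{r-1}]]$.

**Lemma 6.** $Z_M=\sum_d\kappa^d\operatorname{tr}\mathsf T_d$ *and* $Z_M^!=\sum_d\kappa^d\operatorname{tr}\mathsf T_d^!$.

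*Proof.* Consider a periodic mirror configuration. Partitions grow downward only at ones and shrink only at zeros. So those just above row $1$ are empty outside $I_0$, and those just below row $r$ are empty outside $I_1$. In rows $1,\dots,r$, columns outside $I$ carry empty partitions and contribute nothing, by $(*)$.

The trace of $\mathsf T^!$ therefore sums the mirror version of (3) over all periodic configurations. The factor $\kappa^d$ supplies the correct weight on the glued edges, because $\alpha_{r+1,i}=\kappa^{-1}\alpha_{1,i+l}$.

For the first formula, fix configurations of rows $1,\dots,r$, and put
$$O_i=\Gamma(A_{r,i},B_{r,i})\cdots\Gamma(A_{1,i},B_{1,i}).$$
The trace feeds the output of column $i$ into column $i+l$. It thus produces
$$\prod_{i\bmod l}\langle0|\cdots O_{i+2l}\,\kappa^DO_{i+l}\,\kappa^DO_i\cdots|0\rangle.$$
Columns outside $I$ may be included here, since by $(*)$ they fix the adjacent vacuum. We have $A_{j+mr,i}=\kappa^{-m}A_{j,i+ml}$, and likewise for $B$. Also $\kappa^{-D}\Gamma(A,B)\kappa^D=\Gamma(A/\kappa,B/\kappa)$. By (8), the displayed product is the $G_t$ factor in (3). ∎

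### 4.3 The transfer matrices are conjugate

Fix $d\ge0$. We build two finite matrices with columns $I_0$.

- The *top cap* has, for each $k\in I_0$ in decreasing order, $d$ rows whose ones are exactly in the columns $i\ge k$. Its row parameters are independent variables $x_{k,1},\dots,x_{k,d}$.
- The *bottom cap* has, for each $k\in I_0$ in decreasing order, $d$ rows whose zeros are exactly in the columns $i\le k$. Its row parameters are $y_{k,1},\dots,y_{k,d}$.

Rescale the column parameters by powers of $\tau$ so that $\beta$ takes the values $\beta_{1,i}$ just below the top cap and at the start of the bottom cap.

Applying the row operators of the caps to the vacua gives vectors $\phi(x),\phi^!(x)$ and covectors $\omega(y),\omega^!(y)$. Their degree $d$ components are homogeneous of degree $d$ in $x$ and in $1/y$, respectively.

**Lemma 7.** *The coefficients of the degree $d$ monomials in $\phi(x)$ span the degree $d$ part of $\Lambda^{\otimes I_0}$ over $K$. Those of $\omega(y)$ span its dual.*

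*Proof.* In a row of a cap no one precedes a zero, so its horizontal partitions are empty. In each column the zeros also precede the ones. By $(*)$, all annihilation operators therefore act before all creation operators. Hence
$$\phi(x)=\prod_{k,m}\exp\Big(\sum_ng_nx_{k,m}^n\sum_{i\ge k}t^{n(i-k)}p_n^{(i)}\Big).$$
The elements $\sum_{i\ge k}t^{n(i-k)}p_n^{(i)}$ freely generate $\Lambda^{\otimes I_0}$. Since $g_n\ne0$, so do the coefficients of the exponentials, taking one exponential for each $k$. Every monomial of degree $d$ in these generators is a coefficient of $\phi(x)$.

The covector $\omega(y)$ is evaluation at $p_n^{(i)}=\sum_{k\ge i}\sum_my_{k,m}^{-n}$. It sends the successive differences of the $p_n^{(i)}$ to power sums in disjoint sets of $d$ variables. It is therefore injective in degree $d$. ∎

Apply (9) to the top cap placed directly above the bottom cap. This gives
$$\omega(y)\phi(x)=\omega^!(y)\phi^!(x).\tag{10}$$
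Next apply (9) to the matrix on columns $I$ obtained by stacking

1. the top cap, extended to the left by zeros;
2. rows $1,\dots,r$ of $M$;
3. the bottom cap, translated to $I_1$ and extended to the right by ones.

Specialize its column ratios so that the middle rows have the periodic parameters of $M$. By $(*)$, in both models the extensions merely insert vacua and project onto vacua. The translated bottom cap has the same covector as before, since $\beta_{r+1,i-l}/\beta_{1,i}$ does not depend on $i$. Thus
$$\omega(y)\,\mathsf T\,\phi(x)=\omega^!(y)\,\mathsf T^!\,\phi^!(x).\tag{11}$$

By Lemma 7, choose degree $d$ monomials whose coefficients in $\phi$ and $\omega$ form invertible matrices $\mathsf F$ and $\mathsf G$. Let $\mathsf F^!$ and $\mathsf G^!$ consist of the coefficients of the same monomials in $\phi^!$ and $\omega^!$. These matrices are also square, because $H_{I_0}$ and $H^!_{I_0}$ have the same rank in degree $d$. Equations (10) and (11) give
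$$\mathsf G\mathsf F=\mathsf G^!\mathsf F^!,\qquad\mathsf G\mathsf T_d\mathsf F=\mathsf G^!\mathsf T_d^!\mathsf F^!.$$
The first identity shows that $\mathsf F^!$ and $\mathsf G^!$ are invertible. The two together give
$$\mathsf F^{-1}\mathsf T_d\mathsf F=(\mathsf F^!)^{-1}\mathsf T_d^!\mathsf F^!.$$
The traces agree for every $d$, and Lemma 6 proves Theorem A. ∎

**Example.** For $\mathrm{Hilb}^2(\mathbb C^2)$ and the row $\cdots0\,0\,1\,0\,0\,1\,1\cdots$, formula (2) is
$$\mathrm{Ver}=\sum_{d,e\ge0}v^{d+2e}\frac{(t)_d(t)_e}{(q)_d(q)_e}\,\frac{(tu)_{d+e}(qu)_d(u^2)_d(\tau u)_d}{(qu)_{d+e}(tu)_d(\tau u^2)_d(u)_d}.$$
Theorem A says that $\mathrm{Ver}/(\mathrm{Ver}|_{u=0})$ is invariant under $(u,t)\leftrightarrow(v,\tau)$. As a check, the $q$-binomial theorem gives its coefficients of $v^1$ and $u^1$ as $cu/(1-\tau u^2)$ and $cv/(1-tv^2)$, where $c=(1-t)(1-\tau)/(1-q)$.

## 5. Proof of Theorem B

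We use two known facts about $S$.

**(S1) Pole cancellation** [AO, §6, Theorem 5]. Let $\Phi(w)=(w)_\infty$, extended multiplicatively. For small generic $z$, the function
$$\sum_{M'}\mathrm{Stab}(M)|_{M'}\,\frac{(\det T^{1/2}_{M'})^{-1/2}}{\Phi(T^*_{M'}X)}\,\mathrm{Ver}_{M'}$$
has no poles in a region $0<|u_j|<\varepsilon$.

We have $\epsilon\,G_t(T^+)/\Theta(T^+)=(\det T^{1/2})^{-1/2}/\Phi(T^*X)$. By the last assertion of Lemma 1, the function
$$Y_M:=\sum_{M'}S_{MM'}Z_{M'}$$
also has no poles in such a region.

**(S2) Quasi-periodicity** [AO, §3; KS, §3]. We have $S_{MM}=1$. Multiplying all $v_i$ by $q$ multiplies $S_{MM'}$ by a constant times a monomial in $u$. Multiplying all $u_j$ by $q$ multiplies it by a constant times $v^e$, where $e_i$ is the total $u$-degree of $\det V_i|_{M'}/\det V_i|_M$.

If $M'\ne M$ and $S_{MM'}\ne0$, then $e\ge0$ and $e\ne0$. Indeed, $M$ and $M'$ are then joined by a chain of attracting invariant curves. The bundles $\det V_i$ are globally generated, and their product is ample.

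By (S1), $Y_M$ has a Laurent expansion in $u$. We compute it on the tori
$$\mathbb T_n=\{|u_j|=\rho_j|q|^n\},\qquad n\to\infty,$$
with generic radii $\rho_j$. Write $|d|=\sum d_i$ and $|u|=\max|u_j|$. Let $C$ denote constants independent of $d$ and $n$.

By (1) and (2), a term of degree $d$ in a vertex function is $v^d$ times a constant bounded by $C^{|d|}$, times at most $C|d|$ factors
$$\frac{1-\tau^{\pm1}cw}{1-cw}.$$
Here $w$ lies in a fixed finite set of nonconstant monomials in $u$ with nonnegative exponents, and $c=q^kt^m$ with $|k|\le|d|$ and $m$ bounded. Since the radii are generic, $|cw|$ stays a fixed distance from $1$ on all the $\mathbb T_n$. So the coefficient of $v^d$ in this term is bounded by $C^{|d|}$ on all the $\mathbb T_n$. It is also holomorphic, with such a bound, on a polydisc of radius $R_d=C^{-1}|q|^{|d|}$.

Fix $k\ge1$. On $\mathbb T_n$, this coefficient differs from its Taylor polynomial of degree less than $k$ by at most $C_k^{|d|+1}|u|^k$. For $|u|\le R_d/2$ this is Cauchy's estimate. For $|u|>R_d/2$, bound the coefficient and the polynomial separately.

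The number of configurations grows polynomially in $|d|$, so these bounds can be summed for small $v$. Thus, if $v$ is small enough in terms of $k$, every $Z_{M'}$ is bounded on $\mathbb T_n$ as $n\to\infty$. Moreover, it equals the part of its formal $u$-expansion of degree less than $k$, plus $O(|q|^{nk})$.

After shrinking $v$ further, (S2) gives $S_{MM'}=O(|q|^{nk})$ on $\mathbb T_n$ for $M'\ne M$.

Now fix $m\in\mathbb Z^r$ and take $k>\sum m_j$. Integrate $u^{-m}Y_M$ over $\mathbb T_n$ and let $n\to\infty$. For small generic $v$, the coefficient of $u^m$ in $Y_M$ equals the coefficient of $u^m$ in the formal series $Z_M$. In particular, it vanishes unless $m\ge0$.

By Theorem A, this is the coefficient of $u^m$ in $Z_M^!$. Both coefficients are meromorphic in $v$, so they agree on the whole domain. Finally, $Z_M^!$ is by definition the sum of its series in $u$. Hence $Y_M=Z_M^!$. ∎

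## 6. Proof of Theorem C

By symmetry, assume that tangent characters separate the fixed points of $X^!$. Then the $N_M^!$ are distinct. Theorem B for $X$ and for $X^!$ gives
$$(S^!S-1)Z=0,\tag{12}$$
where $Z$ is the column vector of the $Z_M$.

We first show that, for generic $u,v$, the series $Z_M(u,sv)$ are linearly independent over $\mathbb C[s]$. For each bound on the degrees of the coefficients, independence is a maximal rank condition on a matrix of functions regular at $u=0$. So it suffices to check it there.

By (6), at $u=0$ the series are $G_\tau(N_M^!)$ evaluated at $sv$. They satisfy first order $q$-difference equations over $\mathbb C(s)$. No ratio of two of them is rational, since a monomial of top $v$-degree in $(1-\tau)(N_M^!-N_{M'}^!)$ produces infinitely many zeros or poles. Comparing a shortest linear relation with its $q$-shift now proves independence.

By (S2), each entry in a fixed row of $S^!S-1$ is a finite sum of functions $E_{M,\mu}$ with $E_{M,\mu}(u,qv)=\mu(u)E_{M,\mu}(u,v)$. Here $M$ labels the column, and the multipliers $\mu$ are distinct. Evaluating (12) at $(u,q^nv)$ gives
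$$\sum_{M,\mu}E_{M,\mu}(u,v)\,\mu^nZ_M(u,q^nv)=0\qquad(n\gg0).$$
Expanding $Z_M$ turns this into an absolutely convergent sum of geometric progressions in $n$. Their ratios $\mu q^k$ accumulate only at $0$, so the total coefficient of each ratio vanishes. For each $\mu_0$ this says
$$\sum_M\Big(\sum_mE_{M,\mu_0q^m}s^m\Big)Z_M(u,sv)=0.$$
By independence all $E_{M,\mu}$ vanish, and $S^!S=1$.

It remains to check the hypothesis for $\mathcal M_{r,n}$. Put $x=\kappa$ and $y=t/\kappa$. Let $w_1,\dots,w_r$ be the framing weights and $\nu_1,\dots,\nu_r$ the diagrams of a fixed point. Set
$$J=W-(1-x)(1-y)V=\sum_jw_jJ_{\nu_j},\qquad J_\nu=1-(1-x)(1-y)\sum_{(m,m')\in\nu}x^my^{m'},$$
with box coordinates starting at $0$. The formula for $P$ gives
$$JJ^*=WW^*-(1-x)(1-y)\,TX.$$
So the tangent character determines $J_{\nu_1}J_{\nu_1}^*$ if $r=1$, and all $J_{\nu_j}J_{\nu_{j'}}^*$ with $j\ne j'$ if $r>1$.

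Let $\nu\ne\varnothing$, and view $J_\nu$ as a polynomial in $x$. Its lowest coefficient is a monomial. Its highest coefficient is $1-y^m$ for some $m>0$, which has a simple zero at $y=1$. Also $J_\nu(x,1)=J_\nu(1,y)=1$.

In any factorization of $J_\nu$ into two Laurent polynomials, one factor therefore has both extreme coefficients nonzero at $y=1$. That factor becomes a monomial at $y=1$, so it involves a single power of $x$. Its coefficient divides a monomial, so the factor is a unit. Hence $J_\nu$ is irreducible.

The extreme coefficients also show that $J_\nu$ is not associate to any $J_\mu^*$. The values at $x=1$ and $y=1$ show that it is associate to $J_\mu$ only if $\mu=\nu$. By unique factorization, $J_\nu J_\mu^*$ determines the pair $(\nu,\mu)$. Thus the tangent character determines the fixed point. ∎

## References

[AO] M. Aganagic, A. Okounkov, *Elliptic stable envelopes*, J. Amer. Math. Soc. 34 (2021), 79–133.

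[AO2] M. Aganagic, A. Okounkov, *Quasimap counts and Bethe eigenfunctions*, Mosc. Math. J. 17 (2017).

[BD] T. M. Botta, H. Dinkins, *Vertex functions for bow varieties and their mirror symmetry*, arXiv:2507.13219.

[BR] T. M. Botta, R. Rimányi, *Bow varieties: stable envelopes and their 3d mirror symmetry*, arXiv:2308.07300.

[C] *Circle exchange for stable pairs on balanced local curves*, arXiv:2612.13019.

[D] H. Dinkins, *3d mirror symmetry of the cotangent bundle of the full flag variety*, arXiv:2011.08603.

[DS] H. Dinkins, A. Smirnov, *Quasimaps to zero-dimensional $A_\infty$-quiver varieties*, Int. Math. Res. Not. (2022), 1123–1153.

[FOS] M. Fukuda, Y. Ohkubo, J. Shiraishi, *Generalized Macdonald functions on Fock tensor spaces and duality formula for changing preferred direction*, Comm. Math. Phys. 380 (2020).

[KS] Y. Kononov, A. Smirnov, *Pursuing quantum difference equations II: 3D-mirror symmetry*, arXiv:2008.06309.

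[KZ] P. Koroteev, A. M. Zeitlin, *3d mirror symmetry for instanton moduli spaces*, arXiv:2105.00588.

[KZ2] P. Koroteev, A. M. Zeitlin, *qKZ/tRS duality via quantum K-theoretic counts*, Math. Res. Lett. 28 (2021).

[M] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[NS] M. Noumi, J. Shiraishi, *A direct approach to the bispectral problem for the Ruijsenaars–Macdonald q-difference operators*, arXiv:1206.5364.

[NT] H. Nakajima, Y. Takayama, *Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type A*, Selecta Math. 23 (2017).

[O] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, arXiv:1512.07363.

[RSVZ] R. Rimányi, A. Smirnov, A. Varchenko, Z. Zhou, *3d mirror symmetry and elliptic stable envelopes*, arXiv:1902.03677.

[SZ] A. Smirnov, Z. Zhou, *3d mirror symmetry and quantum K-theory of hypertoric varieties*, Adv. Math. 395 (2022).

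[Z] Y. Zenkevich, *Hanany–Witten brane crossing and Ding–Iohara–Miki algebra*, preprint, 2022.
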